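\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title[Harmonic Weyl curvature and nonzero signature]{Four-manifolds with harmonic Weyl curvature and nonzero signature are Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study smooth (not necessarily complete) connected oriented 4-manifolds with harmonic Weyl curvature, i.e. $\delta W=0$. We prove that either the metric is Einstein, or $W^+$ and $W^-$ have the same eigenvalues at every point. In particular a compact such manifold of nonzero signature is Einstein. This was known for metrics of constant scalar curvature, by a theorem of Bourguignon, and for real analytic metrics.

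It follows that many compact 4-manifolds carry no smooth metric with $\delta W=0$; for instance $\CP^2\# k\overline{\CP}{}^2$ carries one if and only if $k\le 8$. We also remove analyticity from the classification under nonnegative biorthogonal curvature. The proof combines the eigenframe analysis of the Codazzi tensor $Rc-\frac R6g$ with a unique continuation theorem for curvature identities, valid in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M^n,g)$, $n\ge4$, has harmonic Weyl curvature if its Weyl tensor satisfies $\delta W=0$. Equivalently,
\[
\A:=Rc-\frac{R}{2n-2}\,g
\]
is a Codazzi tensor, where $Rc$ is the Ricci tensor and $R$ the scalar curvature. Einstein metrics and locally conformally flat metrics have this property. So do metrics with harmonic curvature, which are those with $\delta W=0$ and constant $R$. A basic problem is to decide which compact manifolds carry such metrics; see \cite[Chapter 16]{Be}. All metrics in this paper are of class $C^\infty$.

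\smallskip
In dimension four, Bourguignon \cite{Bo} proved that a compact oriented manifold with harmonic curvature and nonzero signature is Einstein. The local fact behind this needs only $\delta W=0$: at a point where $Rc\neq\frac R4g$, the two halves $W^\pm$ of the Weyl tensor have the same eigenvalues \cite{Bo, DS}. If $g$ is real analytic and not Einstein, such points are dense, and the signature integral vanishes. Metrics with harmonic curvature are analytic \cite{DG}; for their local structure see \cite{De3}.

\smallskip
Metrics with $\delta W=0$ need not be analytic. They can be Einstein on an open set without being Einstein everywhere, even if $W$ has no zeros (Remark \ref{example}). The local fact says nothing on such an open set, which could carry the whole signature. Accordingly, analyticity is a hypothesis in a number of rigidity theorems, e.g. in \cite{Co, CR, Ri} and \cite[Corollary 1.2]{CT}, while the restrictions found by Gursky \cite{Gu} for smooth metrics require a sign of the Yamabe invariant. Topological obstructions to $\delta W=0$ are sometimes quoted without any proviso, as in the introduction of \cite{CMMP}. But we know of no proof that even one compact 4-manifold fails to carry a smooth metric with $\delta W=0$.

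\medskip
This article settles the problem for smooth metrics when the signature is nonzero. Our main theorem is local.

\begin{thm}\label{local}
Let $(M,g)$ be a connected oriented four dimensional (not necessarily complete) Riemannian manifold with harmonic Weyl curvature. Then at least one of the following holds.

\smallskip
{\rm (i)} $g$ is an Einstein metric.

{\rm (ii)} At every point of $M$, $W^+$ and $W^-$ have the same eigenvalues, counted with multiplicity.
\end{thm}

Write $\chi$ for the Euler characteristic and $\tau$ for the signature. In the compact case we obtain the following.

\begin{thm}\label{signature}
A compact connected oriented 4-manifold with harmonic Weyl curvature and $\tau\ne0$ is Einstein. In particular $2\chi\ge3|\tau|$.
\end{thm}

\begin{cor}\label{nonexist}
{\rm (i)} $\CP^2\#k\overline{\CP}{}^2$ admits a metric with $\delta W=0$ if and only if $k\le8$.

{\rm (ii)} If $X$ is any compact connected oriented 4-manifold, then $X\#k\overline{\CP}{}^2$ admits no metric with $\delta W=0$ for all large $k$.

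{\rm (iii)} A smooth manifold homeomorphic to the $K3$ surface admits a metric with $\delta W=0$ only if it is diffeomorphic to the $K3$ surface.
\end{cor}

In contrast with (ii), Taubes \cite{Ta} showed that $X\#k\overline{\CP}{}^2$ admits a metric with $W^+=0$, hence with $\delta W^+=0$, for all large $k$.

\smallskip
Theorem \ref{local} is also useful when $\tau=0$. The biorthogonal curvature of a tangent 2-plane is the average of its sectional curvature and that of its orthogonal complement. Costa \cite{Co} classified compact 4-manifolds with $\delta W=0$ and nonnegative biorthogonal curvature, up to the Einstein case, for analytic metrics. For smooth metrics we prove the following.

\begin{thm}\label{biorth}
A compact connected 4-manifold with harmonic Weyl curvature and nonnegative biorthogonal curvature is one of the following.

\smallskip
{\rm (i)} $g$ is an Einstein metric.

{\rm (ii)} $g$ is locally conformally flat.

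{\rm (iii)} $g$ is locally a product of two surfaces of constant curvatures $\kappa_1,\kappa_2$ with $\kappa_1+\kappa_2>0$.
\end{thm}

Our argument has parallels with Kim's classification of 4-dimensional gradient Ricci solitons with $\delta W=0$ \cite{Ki}, later extended to all dimensions in \cite{Li, Ki2}. Kim sorts points by the multiplicities of the eigenvalues of $\A$, using Derdzi\'nski's lemma \cite{De}. He controls a finite family of curvature functions, the traces of the powers of $Rc$, by differentiating them. Finally he shows that two local types cannot occur on one connected manifold, since a curvature identity valid on an open set holds everywhere. That last step uses the analyticity of solitons.

Without a soliton equation, the sorting by multiplicities still gives the local fact quoted above. For the last step we find a finite family of curvature functions which is closed under the Laplacian, and this replaces analyticity. The resulting statement does not involve $\delta W=0$. By a {\it curvature invariant} we mean a function on $M$ which is given, in every coordinate system, by a fixed real polynomial in the $g^{ij}$, the $g_{ij}$ and their partial derivatives.

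\begin{thm}\label{prop}
Let $(M^n,g)$, $n\ge3$, be a connected Riemannian manifold which is not Einstein. If a curvature invariant vanishes at all points where $Rc\ne\frac Rng$, then it vanishes on $M$.
\end{thm}

Boundary unique continuation theorems for Einstein metrics were proved by Biquard \cite{Bi} and by Anderson and Herzlich \cite{AH}. They compare two Einstein metrics with the same data on a smooth boundary. Here there is no second metric, and no regularity of the boundary of the Einstein region is given. Moreover a single invariant, such as $|W^+|^2-|W^-|^2$, need not satisfy an elliptic equation of its own.

To prove Theorem \ref{prop} we choose a generic point on the boundary of the Einstein region, and consider {\it all} polynomial expressions in the metric which vanish there to infinite order. We apply Hilbert's basis theorem to the symbols of their linearizations, a device familiar from the formal theory of differential equations; see \cite{Ma}. Taking the coefficients in a valuation ring, we obtain finitely many generators which satisfy an elliptic differential inequality with {\it bounded} coefficients. Aronszajn's theorem \cite{Ar} then shows that they vanish.

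\medskip
Section 2 collects two known properties of the Codazzi tensor $\A$, and Section 3 applies them at non-Einstein points in dimension four. In Section 4 we study an elliptic system near a generic boundary point, and in Section 5 we derive the differential inequality. Section 6 contains the proofs of the theorems and a version of Theorem \ref{local} in higher dimensions.

\section{Riemannian manifolds with harmonic Weyl curvature}

We set $R(X,Y)Z=\nabla_X\nabla_YZ-\nabla_Y\nabla_XZ-\nabla_{[X,Y]}Z$ and, in an orthonormal frame, $R_{ijkl}=\langle R(E_i,E_j)E_k,E_l\rangle$. Symmetric 2-tensors are identified with endomorphisms. In this section $(M^n,g)$, $n\geq 4$, has harmonic Weyl curvature. The results of this section and the next are due to Bourguignon \cite{Bo}, Derdzi\'nski \cite{De}, and Derdzi\'nski and Shen \cite{DS}. We include the short proofs.

\begin{lemma}\label{compat}
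Let $E_1,\dots,E_n$ be an orthonormal basis of Ricci eigenvectors at a point, with eigenvalues $\lambda_1,\dots,\lambda_n$. For all $i,j,k,l$ we have
\begin{gather}
\lambda_kW_{ijkl}+\lambda_iW_{jkil}+\lambda_jW_{kijl}=0,\label{cyc}\\
(\lambda_i+\lambda_j-\lambda_k-\lambda_l)W_{ijkl}=0.\label{four}
\end{gather}
\end{lemma}

\begin{proof}
Regard $\A$ as a $TM$-valued 1-form. Since $d^\nabla\A=0$,
\[
0=(d^\nabla d^\nabla\A)(X,Y,Z)=R(X,Y)\A Z+R(Y,Z)\A X+R(Z,X)\A Y .
\]
By the first Bianchi identity we may replace $\A$ by $Rc$. This is (\ref{cyc}) with $R$ in place of $W$. The left side of (\ref{cyc}) is alternating in $i,j,k$, so we may assume that these are distinct. In a Ricci eigenbasis the components of $R$ and $W$ with at least three distinct indices agree, and (\ref{cyc}) follows.

Interchanging $k$ and $l$ in (\ref{cyc}) gives $\lambda_lW_{ijkl}+\lambda_jW_{jkil}+\lambda_iW_{kijl}=0$. Add this to (\ref{cyc}) and use $W_{jkil}+W_{kijl}=-W_{ijkl}$ to get (\ref{four}).
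\end{proof}

\begin{lemma}\label{product}
Suppose that on an open set $\A$ has exactly two eigenvalues $\mu\ne\nu$, each of constant multiplicity at least two. Then $(\mu-\nu)^2g$ is locally a Riemannian product, whose factors are tangent to the eigenspace distributions $D_\mu$ and $D_\nu$.
\end{lemma}

\begin{proof}
Let $X,Y$ be sections of $D_\mu$ and $Z$ a section of $D_\nu$. For any vector $V$,
\[
(\nabla_V\A)(X,Y)=V(\mu)\langle X,Y\rangle,\qquad(\nabla_V\A)(Y,Z)=(\mu-\nu)\langle\nabla_VY,Z\rangle .
\]
The tensor $\nabla\A$ is totally symmetric. For orthonormal $X,Y$ this gives $X(\mu)=(\nabla_X\A)(Y,Y)=(\nabla_Y\A)(X,Y)=0$. In the same way $Z(\nu)=0$. For arbitrary $X,Y$ in $D_\mu$ it gives $(\mu-\nu)\langle\nabla_XY,Z\rangle=Z(\mu)\langle X,Y\rangle$, that is,
\[
\langle\nabla_XY,Z\rangle=\langle X,Y\rangle\,Z(\log|\mu-\nu|).
\]
So the connection $\hat\nabla$ of $(\mu-\nu)^2g$ satisfies $\langle\hat\nabla_XY,Z\rangle=0$. The same holds with $\mu$ and $\nu$ interchanged. Hence both distributions are $\hat\nabla$-parallel, and the local de Rham theorem applies.
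\end{proof}

\section{4-dimensional metrics at non-Einstein points}

In dimension four we regard $W=W^+\oplus W^-$ as an endomorphism of $\Lambda^2=\Lambda^+\oplus\Lambda^-$, with the normalization in which the curvature operator of the unit sphere is the identity.

\begin{prop}\label{spectra}
Let $(M,g)$ be an oriented 4-manifold with harmonic Weyl curvature. At each point where $Rc\ne\frac R4g$, $W^+$ and $W^-$ have the same eigenvalues.
\end{prop}

\begin{proof}
A reflection of $T_xM$ interchanges $\Lambda^+$ and $\Lambda^-$. So the conclusion holds at $x$ if some reflection preserves $W_x$. Let $N$ be the open set where $Rc\ne\frac R4g$, and let $N_1\subset N$ be the open set where $Rc$ has a simple eigenvalue.

At a point of $N_1$ take a Ricci eigenbasis with $\lambda_1$ simple. By (\ref{four}), $W_{1jjl}=0$ for $j,l>1$. Next, at most one of the numbers
\[
\lambda_1+\lambda_2-\lambda_3-\lambda_4,\qquad\lambda_1+\lambda_3-\lambda_4-\lambda_2,\qquad\lambda_1+\lambda_4-\lambda_2-\lambda_3
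\]
is zero, because the sum of any two has the form $2(\lambda_1-\lambda_l)$ with $l>1$. By (\ref{four}), two of $W_{1234},W_{1342},W_{1423}$ vanish, and then so does the third by the Bianchi identity. Thus every component of $W$ in which the index $1$ occurs an odd number of times is zero. So the reflection $E_1\mapsto-E_1$ preserves $W$.

On $N\setminus\overline{N_1}$ there are exactly two eigenvalues, both double. By Lemma \ref{product}, $g$ is there locally conformal to a product of two surfaces. Hence $W$ is preserved by the reflection in any vector tangent to one of the factors.

The union of $N_1$ and $N\setminus\overline{N_1}$ is dense in $N$, and the proposition follows by continuity.
\end{proof}

\begin{remark}\label{example}
The set $N$ need not be dense, even when $W$ has no zeros. Let $h_2$ be the unit round metric on $\mathbb S^2$. Let $h_1$ be a metric on $\mathbb S^2$ whose curvature $\kappa>0$ is not constant, but equals $1$ on some open set. The product $h_1+h_2$ is K\"ahler for both orientations and has scalar curvature $2(\kappa+1)$. By \cite{De2},
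\[
g=(\kappa+1)^{-2}(h_1+h_2)
\]
therefore satisfies $\delta W^+=\delta W^-=0$. It is Einstein on an open set. But $|W|_g$ is a positive constant times $(\kappa+1)^3$, which is constant on an open set without being constant. So $g$ is not analytic in any coordinates, and in particular it is not Einstein on all of $\mathbb S^2\times\mathbb S^2$.
\end{remark}

\section{Elliptic systems near a generic boundary point}

In this section and the next we work in the following setting. Let $U\subset\Omega\subset\mathbb R^n$ be open sets. We assume that $\Sigma:=\Omega\cap\partial U$ is not empty, and that every point of $\Sigma$ is a limit of points of $\Omega\setminus\overline U$. Let $w=(w_1,\dots,w_m)$ be smooth on $\Omega$ and satisfy
\begin{equation}\label{system}
\sum_{i,j}a^{ij}(w)\,\partial_i\partial_jw_c=Q_c(w,\partial w)\quad\text{on }U,\qquad c=1,\dots,m.
\end{equation}
Here $a^{ij}=a^{ji}$ and $Q_c$ are real polynomials, and the matrix $(a^{ij}(w))$ is positive definite on $\Omega$. No equation is assumed outside $U$.

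If $p$ is a polynomial in indeterminates $y_{c,\alpha}$, where $1\le c\le m$ and $\alpha\in\mathbb N^n$, we write $p[w]$ for the function on $\Omega$ obtained by substituting $\partial^\alpha w_c$ for $y_{c,\alpha}$. Our goal is the next proposition.

\begin{prop}\label{ucp}
Let $P$ be a real polynomial in the $y_{c,\alpha}$. If $P[w]$ vanishes to infinite order at every point of $\Sigma$, then $P[w]$ vanishes on a nonempty open subset of $U$.
\end{prop}

Let $\F\subset\mathbb R$ be the countable field generated by the coefficients of $a^{ij}$, $Q_c$ and $P$. Set $\Pol=\F[y_{c,\alpha}]$, and let $\Pol_k$ be the subring generated over $\F$ by the $y_{c,\alpha}$ with $|\alpha|\le k$. Let $\epsilon_1,\dots,\epsilon_n$ be the unit multi-indices. The $\F$-linear derivations $D_i$ of $\Pol$ given by $D_iy_{c,\alpha}=y_{c,\alpha+\epsilon_i}$ commute, and $(D_ip)[w]=\partial_i(p[w])$.

\begin{lemma}\label{generic}
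There is a point $x_0\in\Sigma$ with the following property. If $p\in\Pol$ and $p[w](x_0)=0$, then $p[w]$ vanishes on a neighborhood of $x_0$ in $\Sigma$.
\end{lemma}

\begin{proof}
For each $p$, the boundary in $\Sigma$ of the closed set $\Sigma\cap\{p[w]=0\}$ is closed and nowhere dense in $\Sigma$. Since $\Pol$ is countable and $\Sigma$ is locally compact, Baire's theorem gives a point outside all these boundaries.
\end{proof}

We fix such a point $x_0$. For $p\in\Pol$, let $v(p)\in\mathbb N\cup\{\infty\}$ be the order of vanishing of $p[w]$ at $x_0$. Taylor expansion gives $v(pq)=v(p)+v(q)$ and $v(p+q)\ge\min(v(p),v(q))$. So
\[
I:=\{p\in\Pol\ |\ v(p)=\infty\}
\]
is a prime ideal, and $D_iI\subset I$. It contains $P$. Since $x_0\in\overline U$, it also contains the polynomials
\[
F_c:=\sum_{i,j}a^{ij}\,y_{c,\epsilon_i+\epsilon_j}-Q_c,
\]
for which $F_c[w]=0$ on $U$. The choice of $x_0$ allows us to divide.

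\begin{lemma}\label{division}
Let $p,q\in\Pol$ with $q\notin I$. The following hold in some neighborhood of $x_0$.

{\rm (i)} $q[w]$ has no zeros in $U$.

{\rm (ii)} If $v(p)\ge v(q)$, then $p[w]=\varphi\,q[w]$ for a smooth function $\varphi$.

{\rm (iii)} If $p\in I$, then $\varphi$ and its derivatives of order at most two vanish on $\Sigma$.
\end{lemma}

\begin{proof}
If $v(q)=0$, then (i) and (ii) are clear, and (iii) follows from Lemma \ref{generic} applied to the $D^\alpha p$ with $|\alpha|\le2$.

Suppose that $v(q)=\ell>0$. For some $\alpha$ with $|\alpha|=\ell-1$, the function $t=(D^\alpha q)[w]$ satisfies $t(x_0)=0$ and $dt(x_0)\ne0$. Take $t$ as the first coordinate on a small coordinate cube centered at $x_0$. By Lemma \ref{generic} we may assume that $\Sigma\subset\{t=0\}$ in this cube. Each of the half cubes $\{t>0\}$, $\{t<0\}$ is connected and misses $\Sigma$, so it lies in $U$ or in $\Omega\setminus\overline U$. Both of these open sets accumulate at $x_0$, so each contains one half cube. Hence in the cube $\Sigma=\{t=0\}$, and $U$ is a half cube.

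Now let $r\in\Pol$ and let $j\le v(r)$ be an integer. By Lemma \ref{generic}, the finitely many derivatives of $r[w]$ of order less than $j$ vanish on $\{t=0\}$ near $x_0$. So $r[w]$ is $t^j$ times a smooth function near $x_0$. For $r=q$ and $j=\ell$ this smooth function is nonzero at $x_0$, which gives (i). Taking $r=p$ with $j=\ell$ gives (ii), and with $j=\ell+3$ gives (iii).
\end{proof}

Let $S$ be the localization of $\Pol$ at $I$, with maximal ideal $\m$ and residue field $K$. We write $\bar f\in K$ for the residue of $f\in S$. Let $S_k\subset S$ be the localization of $\Pol_k$ at $I\cap\Pol_k$. It is a Noetherian local ring, with maximal ideal $\m_k=\m\cap S_k$ and residue field $K_k\subset K$. The $D_i$ extend to $S$, map $S_k$ into $S_{k+1}$ and preserve $\m$. So they also act on $K$.

By Lemma \ref{division} (i), each $f=p/q\in S$ defines a smooth function $f[w]=p[w]/q[w]$ on $U\cap B$, for a small ball $B$ around $x_0$ depending on $f$. This assignment respects sums, products and derivatives. Finally, $v$ induces a valuation $v:K\to\mathbb Z\cup\{\infty\}$. Its valuation ring
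\[
\Oo:=\{\theta\in K\ |\ v(\theta)\ge0\}
\]
is $K$ itself or a discrete valuation ring. In both cases it is a local principal ideal domain, and it contains the residues of all elements of $\Pol$.

\begin{lemma}\label{ring}
{\rm (i)} If $f\in S$ and $\bar f\in\Oo$, then $f[w]$ is bounded on $U$ near $x_0$.

{\rm (ii)} If $f\in\m$, then the extension of $f[w]$ by zero outside $U$ is of class $C^2$ near $x_0$. Its derivatives of order at most two vanish outside $U$.

{\rm (iii)} $D_i\Oo\subset\Oo$.
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Lemma \ref{division} (ii) and (iii). For (iii), let $v(p)\ge v(q)$ with $q\notin I$, and write $p[w]=\varphi\,q[w]$. Then $(qD_ip-pD_iq)[w]=q[w]^2\,\partial_i\varphi$ vanishes to order at least $v(q^2)$ at $x_0$.
\end{proof}

\section{Linearization and a closed differential inequality}

Let $T$ be the $K$-vector space with basis $\{e_{c,\alpha}\}$. Let $T_k$ be the subspace spanned by the $e_{c,\alpha}$ with $|\alpha|\le k$, and let $T^\circ$ be the $\Oo$-span of all the $e_{c,\alpha}$. We define the linearization $d:S\to T$ by
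\[
df=\sum_{c,\alpha}\overline{\Big(\frac{\partial f}{\partial y_{c,\alpha}}\Big)}\,e_{c,\alpha}.
\]
Then $d\Pol\subset T^\circ$, and
\begin{equation}\label{linear}
d(hf)=\bar h\,df\qquad\text{for }h\in S,\ f\in\m .
\end{equation}
Let $D_i$ act on $T$ by $D_i(\theta e_{c,\alpha})=(D_i\theta)e_{c,\alpha}+\theta e_{c,\alpha+\epsilon_i}$. The commutator of $\partial/\partial y_{c,\alpha}$ with $D_i$ is $\partial/\partial y_{c,\alpha-\epsilon_i}$, or zero if $\alpha_i=0$. Therefore $d(D_if)=D_i(df)$. By Lemma \ref{ring} (iii), $D_iT^\circ\subset T^\circ$.

Let $V_k\subset T_k$ be the $K$-span of $d\m_k$, and set $\Gamma_k=V_k\cap T^\circ$. The $\Oo$-module $\Gamma_k$ is free of finite rank and spans $V_k$ over $K$. We have $\Gamma_k\subset\Gamma_{k+1}$ and $D_i\Gamma_k\subset\Gamma_{k+1}$.

\begin{lemma}\label{algebra}
{\rm (i)} If $f_1,\dots,f_r\in\m_k$ and $df_1,\dots,df_r$ span $V_k$ over $K$, then $f_1,\dots,f_r$ generate the ideal $\m_k$ of $S_k$.

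{\rm (ii)} $V_{k+1}\cap T_k=V_k$, and so $\Gamma_{k+1}\cap T_k=\Gamma_k$.

{\rm (iii)} There are $u_1,\dots,u_r\in\m_k$ such that $du_1,\dots,du_r$ is an $\Oo$-basis of $\Gamma_k$.
\end{lemma}

\begin{proof}
We use two standard facts on K\"ahler differentials in characteristic zero \cite[Proposition 16.3, Corollary 16.13 and Theorem 16.14]{Ei}. First, the conormal sequence
\begin{equation}\label{conormal}
0\longrightarrow\m_k/\m_k^2\stackrel{d}{\longrightarrow}\bigoplus_{c,\,|\alpha|\le k}K_k\,e_{c,\alpha}\longrightarrow\Omega_{K_k/\F}\longrightarrow0
\end{equation}
is exact. Second, the differentials of a transcendence basis of $K_k$ over $\F$ form a basis of $\Omega_{K_k/\F}$.

In (i), the $df_b$ span $d\m_k$ over $K_k$, since rank is unchanged by a field extension. By (\ref{conormal}) the $f_b$ span $\m_k/\m_k^2$, and Nakayama's lemma applies.

By (\ref{conormal}), $T_k/V_k=K\otimes_{K_k}\Omega_{K_k/\F}$. A transcendence basis of $K_k$ extends to one of $K_{k+1}$. So the natural map $T_k/V_k\to T_{k+1}/V_{k+1}$ is injective, which is (ii).

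For (iii), choose $f_1,\dots,f_r\in\m_k$ whose linearizations form a $K_k$-basis of $d\m_k$. Consider the matrix whose rows are the coefficients of the $df_b$. Choose an $r\times r$ submatrix whose determinant has the least valuation, and multiply the matrix on the left by the inverse of this submatrix. By Cramer's rule, each entry of the new matrix is zero or, up to sign, an $r\times r$ minor divided by the chosen one. So it lies in $\Oo$. The new matrix contains an identity submatrix, so its rows form an $\Oo$-basis of $\Gamma_k$. By (\ref{linear}) these rows are linearizations of elements of $\m_k$.
\end{proof}

\begin{lemma}\label{finite}
For all large $k$ we have $\Gamma_{k+1}=\Gamma_k+D_1\Gamma_k+\dots+D_n\Gamma_k$.
\end{lemma}

\begin{proof}
Let $\Oo[\xi]=\Oo[\xi_1,\dots,\xi_n]$, and let $e_1,\dots,e_m$ be the standard basis of $\Oo[\xi]^m$. The symbol of $\gamma=\sum\theta_{c,\alpha}e_{c,\alpha}\in\Gamma_k$ is
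\[
\sigma_k(\gamma)=\sum_{c,\,|\alpha|=k}\theta_{c,\alpha}\,\xi^\alpha e_c .
\]
Since $\sigma_{k+1}(D_i\gamma)=\xi_i\sigma_k(\gamma)$, the sum $\bigoplus_k\sigma_k(\Gamma_k)$ is a graded submodule of $\Oo[\xi]^m$. It is finitely generated, by Hilbert's basis theorem. So $\sigma_{k+1}(\Gamma_{k+1})=\sum_i\xi_i\sigma_k(\Gamma_k)$ for all large $k$.

For such $k$ and $\gamma\in\Gamma_{k+1}$, there are therefore $\gamma_i\in\Gamma_k$ with $\gamma-\sum_iD_i\gamma_i\in\Gamma_{k+1}\cap T_k$. This intersection is $\Gamma_k$ by Lemma \ref{algebra} (ii).
\end{proof}

We now fix $k\ge2$ so large that Lemma \ref{finite} holds and $P\in\Pol_k$. We take $u_1,\dots,u_r$ from Lemma \ref{algebra} (iii), and set $u=(u_1[w],\dots,u_r[w])$.

\begin{lemma}\label{control}
If $f\in\m_{k+1}$ and $df\in T^\circ$, then there is a constant $C$ such that $|f[w]|\le C(|u|+|\nabla u|)$ on $U$ near $x_0$.
\end{lemma}

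\begin{proof}
For $\theta\in\Oo$ we have $D_i(\theta\,du_b)=(D_i\theta)\,du_b+\theta\,d(D_iu_b)$ with $D_i\theta\in\Oo$. So by Lemma \ref{finite}, the linearizations of the $u_b$ and the $D_iu_b$ generate $\Gamma_{k+1}$ over $\Oo$. A generating set of a free module of finite rank over a local ring contains a basis. Hence we can select $\eta_1,\dots,\eta_s$ among the $u_b$ and $D_iu_b$ so that $d\eta_1,\dots,d\eta_s$ is an $\Oo$-basis of $\Gamma_{k+1}$. It is then also a $K$-basis of $V_{k+1}$.

By Lemma \ref{algebra} (i), $f=\sum_jh_j\eta_j$ with $h_j\in S_{k+1}$. By (\ref{linear}), $df=\sum_j\bar h_j\,d\eta_j$. Since $df\in\Gamma_{k+1}$, each $\bar h_j$ lies in $\Oo$. By Lemma \ref{ring} (i) the functions $h_j[w]$ are bounded on $U$ near $x_0$, and the estimate follows.
\end{proof}

The system (\ref{system}) enters in the next lemma. Write $L=\sum_{i,j}a^{ij}(w)\,\partial_i\partial_j$.

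\begin{lemma}\label{inequality}
There is a constant $C$ such that $|Lu|\le C(|u|+|\nabla u|)$ on $U$ near $x_0$.
\end{lemma}

\begin{proof}
For $b=1,\dots,r$ set
\[
f_b=\sum_{i,j}a^{ij}D_iD_ju_b-\sum_{c,\,|\alpha|=k}\frac{\partial u_b}{\partial y_{c,\alpha}}\,D^\alpha F_c .
\]
The elements $D_iD_ju_b$ and $D^\alpha F_c$ lie in $\m$, so $f_b\in\m$. Up to elements of $S_{k+1}$, each of the two sums equals
\[
\sum_{i,j}\ \sum_{c,\,|\alpha|=k}a^{ij}\,\frac{\partial u_b}{\partial y_{c,\alpha}}\,y_{c,\alpha+\epsilon_i+\epsilon_j}.
\]
Hence $f_b\in\m_{k+1}$. By (\ref{linear}),
\[
df_b=\sum_{i,j}\overline{a^{ij}}\,D_iD_j(du_b)-\sum_{c,\,|\alpha|=k}\overline{\Big(\frac{\partial u_b}{\partial y_{c,\alpha}}\Big)}\,d(D^\alpha F_c).
\]
The first sum lies in $T^\circ$, because $du_b\in T^\circ$ and the $D_i$ preserve $T^\circ$. In the second sum the scalar factors are coefficients of $du_b$, so they lie in $\Oo$, while $D^\alpha F_c\in\Pol$. Thus $df_b\in T^\circ$, and Lemma \ref{control} applies to $f_b$. On $U$ we have $(D^\alpha F_c)[w]=0$, so $f_b[w]=L(u_b[w])$.
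\end{proof}

We recall Aronszajn's theorem \cite{Ar}, in its form for systems. Let $L$ be a scalar second order elliptic operator with smooth real coefficients on a ball $B$. If a vector-valued $C^2$ function $u$ satisfies $|Lu|\le C(|u|+|\nabla u|)$ on $B$ and vanishes on a nonempty open subset, then $u=0$ on $B$.

\begin{proof}[Proof of Proposition \ref{ucp}]
Extend $u$ by zero outside $U$. By Lemma \ref{ring} (ii) and Lemma \ref{inequality}, on a small ball $B$ around $x_0$ the extension is of class $C^2$ and satisfies $|Lu|\le C(|u|+|\nabla u|)$ everywhere. It vanishes on the nonempty open set $B\setminus\overline U$. So $u=0$ on $B$.

Now $P\in\m_k$, and by Lemma \ref{algebra} (i), $P=\sum_bh_bu_b$ with $h_b\in S_k$. Therefore $P[w]=0$ on the intersection of $U$ with a ball around $x_0$, which is a nonempty open set.
\end{proof}

\section{Rigidity of metrics with harmonic Weyl curvature}

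We first deduce Theorem \ref{prop} from Proposition \ref{ucp}, and then combine it with Proposition \ref{spectra}.

\begin{proof}[Proof of Theorem \ref{prop}]
Let $N$ be the nonempty open set where $Rc\ne\frac Rng$, and let $P$ be a curvature invariant which vanishes on $N$. Then $P$ vanishes to infinite order on $\overline N$. Suppose that $P(x_1)\ne0$, and let $U$ be the connected component of $M\setminus\overline N$ containing $x_1$. By Schur's lemma, $Rc=\lambda g$ on $U$ for a constant $\lambda$.

Since $M$ is connected and $U\neq M$, the boundary $\partial U$ is not empty. It is contained in $\overline N$, and $N$ is disjoint from $\overline U$. So every point of $\partial U$ is a limit of points outside $\overline U$.

Take harmonic coordinates on a neighborhood $\Omega$ of a point of $\partial U$; they are smooth because $g$ is. In these coordinates, the Einstein equation on $U\cap\Omega$ reads \cite{DK}
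\[
\sum_{k,l}g^{kl}\partial_k\partial_lg_{ij}=-2\lambda g_{ij}+Q_{ij},
\]
where $Q_{ij}$ is a polynomial in the entries of $g$, $g^{-1}$ and $\partial g$. Differentiating $g^{-1}g=\mathrm{Id}$ twice gives equations of the same form for the $g^{ij}$. So $w=(g_{ij},g^{ij})$ satisfies a system (\ref{system}) on $U\cap\Omega$.

By Proposition \ref{ucp}, $P$ vanishes on a nonempty open subset of $U$. Einstein metrics are real analytic in harmonic coordinates \cite{DK}, and $U$ is connected. Hence $P=0$ on $U$, contradicting $P(x_1)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $*$ be the Hodge operator on $\Lambda^2$. Then $\tr(*W^j)=\tr(W^+)^j-\tr(W^-)^j$. Set
\[
P=\big(\tr(*W^2)\big)^2+\big(\tr(*W^3)\big)^2 .
\]
In coordinates, $*$ is $\pm\sqrt{\det g}$ times a polynomial in the $g^{ij}$. So $P$ is a curvature invariant. As $W^\pm$ are trace-free symmetric endomorphisms of 3-dimensional spaces, $P$ vanishes at a point exactly when they have the same eigenvalues there. By Proposition \ref{spectra}, $P=0$ wherever $Rc\ne\frac R4g$. If $g$ is not Einstein, Theorem \ref{prop} gives $P=0$ on $M$.
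\end{proof}

\begin{proof}[Proof of Theorem \ref{signature}]
The signature formula
\[
12\pi^2\tau=\int_M\big(|W^+|^2-|W^-|^2\big)\,dv
\]
rules out Theorem \ref{local} (ii). So $g$ is Einstein, and $2\chi\ge3|\tau|$ is the Hitchin--Thorpe inequality \cite{Hi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonexist}]
By \cite{Hi}, a compact oriented Einstein 4-manifold with $2\chi=3|\tau|$ is flat or is covered by a $K3$ surface. With Theorem \ref{signature} this gives (iii), since a manifold homeomorphic to $K3$ is simply connected and has $\chi=24$, $|\tau|=16$.

For $\CP^2\#k\overline{\CP}{}^2$ with $k\ge9$ we have $\tau=1-k\ne0$ and $2\chi-3|\tau|=9-k$. So $k>9$ is excluded by Theorem \ref{signature}. For $k=9$ the manifold is simply connected with $\chi=12$, and it is excluded by the equality case above. For $k\le8$ Einstein metrics exist; see \cite{CLW} and the references there. This proves (i).

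For large $k$, the manifold $X\#k\overline{\CP}{}^2$ has $\tau<0$ and $2\chi-3|\tau|=2\chi(X)+3\tau(X)-k<0$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{biorth}]
We may pass to a double cover and assume that $M$ is oriented. Suppose that $g$ is not Einstein. By Theorem \ref{local}, $W^+$ and $W^-$ have the same eigenvalues $\mu_1\le\mu_2\le\mu_3$ at each point.

Choose unit eigenvectors $\omega^\pm\in\Lambda^\pm$ for $\mu_1$. The plane corresponding to the decomposable form $(\omega^++\omega^-)/\sqrt2$ has biorthogonal curvature $\frac R{12}+\mu_1$. So this number is nonnegative, and $0\le\mu_3\le-2\mu_1\le\frac R6$. Derdzi\'nski's Weitzenb\"ock formula for $\delta W^\pm=0$ \cite{De2} gives
\begin{align*}
\Delta|W^\pm|^2&=2|\nabla W^\pm|^2+R|W^\pm|^2-36\det W^\pm\\
&=2|\nabla W^\pm|^2+(R-6\mu_3)|W^\pm|^2+12\mu_3(\mu_1-\mu_2)^2,
\end{align*}
where $|W^\pm|^2=\mu_1^2+\mu_2^2+\mu_3^2$. All three terms are nonnegative, so integration shows that they vanish. In particular $W$ is parallel.

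If $W=0$ we have (ii). Otherwise $\mu_1=\mu_2<\mu_3$, and $R=6\mu_3$ is a positive constant. Local unit sections of the $\mu_3$-eigenspaces of $W^+$ and $W^-$ are then parallel, and their sum is a parallel decomposable 2-form. So $g$ is locally a product of two surfaces. Since $R=2(\kappa_1+\kappa_2)$ is constant, so are their curvatures $\kappa_1$ and $\kappa_2$. This is (iii).
\end{proof}

Theorem \ref{prop} also gives a criterion in every dimension. For a trace-free symmetric endomorphism $b$ of $T_xM$ set
\[
C_x(b)(X,Y,Z)=W(X,Y)bZ+W(Y,Z)bX+W(Z,X)bY .
\]

\begin{cor}\label{higher}
Let $(M^n,g)$, $n\ge4$, be a connected (not necessarily complete) Riemannian manifold with harmonic Weyl curvature. If $C_x$ is injective at one point $x$, then $g$ is Einstein.
\end{cor}

\begin{proof}
Let $\pi$ be the orthogonal projection of $\operatorname{End}(T_xM)$ onto the trace-free symmetric endomorphisms. The function $P(x)=\det(\pi C_x^*C_x\pi+\mathrm{Id}-\pi)$ is a curvature invariant, and it vanishes exactly where $C_x$ is not injective. By (\ref{cyc}) and the Bianchi identity, $C_x(Rc-\frac Rng)=0$. So $P=0$ wherever $Rc\ne\frac Rng$. If $g$ were not Einstein, Theorem \ref{prop} would give $P=0$ on $M$.
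\end{proof}

\begin{remark}
Let $(M^4,g)$ be compact and connected, with $\delta W=0$ and positive sectional curvature. By Theorem \ref{biorth} it is Einstein or locally conformally flat. In the second case it is conformal to the round $\mathbb S^4$ or $\mathbb{RP}^4$, by the theorems of Myers and Kuiper. The recent preprint \cite{OA} states that in the first case it is homothetic to the round $\mathbb S^4$ or $\mathbb{RP}^4$, or to the Fubini--Study $\CP^2$. Granting that result, which is not used elsewhere in this paper, the classification of such manifolds is complete.
\end{remark}

\begin{remark}
When $\tau\ne0$, Theorem \ref{signature} shows that the existence problem for $\delta W=0$ is the same as that for Einstein metrics. When $\tau=0$ the inequality $2\chi\geq 3|\tau|$ can fail, as conformally flat metrics on connected sums of copies of $\mathbb S^1\times\mathbb S^3$ show. We do not know whether some compact oriented 4-manifold of signature zero admits no metric with harmonic Weyl curvature.
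\end{remark}

\begin{thebibliography}{99}

\bibitem{AH} M.T. Anderson and M. Herzlich, {\em Unique continuation results for Ricci curvature and applications}, J. Geom. Phys. 58 (2008), 179--207.

\bibitem{Ar} N. Aronszajn, {\em A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. (9) 36 (1957), 235--249.

\bibitem{Be} A.L. Besse, {\em Einstein manifolds}, Springer-Verlag, 1987.

\bibitem{Bi} O. Biquard, {\em Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008), 1091--1099.

\bibitem{Bo} J.-P. Bourguignon, {\em Les vari\'et\'es de dimension 4 \`a signature non nulle dont la courbure est harmonique sont d'Einstein}, Invent. Math. 63 (1981), 263--286.

\bibitem{CT} X. Cao and H. Tran, {\em Four-manifolds of pinched sectional curvature}, arXiv:1809.05158.

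\bibitem{CMMP} G. Catino, P. Mastrolia, D.D. Monticelli and F. Punzo, {\em Four dimensional closed manifolds admit a weak harmonic Weyl metric}, arXiv:1810.07047.

\bibitem{CLW} X.X. Chen, C. LeBrun and B. Weber, {\em On conformally K\"ahler, Einstein manifolds}, J. Amer. Math. Soc. 21 (2008), 1137--1168.

\bibitem{Co} E. Costa, {\em Compact 4-manifolds with harmonic Weyl tensor and nonnegative biorthogonal curvature}, arXiv:1505.05430.

\bibitem{CR} E. Costa and E. Ribeiro Jr., {\em 4-dimensional compact manifolds with nonnegative biorthogonal curvature}, arXiv:1311.1057.

\bibitem{De} A. Derdzi\'nski, {\em Classification of certain compact Riemannian manifolds with harmonic curvature and non-parallel Ricci tensor}, Math. Z. 172 (1980), 273--280.

\bibitem{De2} A. Derdzi\'nski, {\em Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983), 405--433.

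\bibitem{De3} A. Derdzi\'nski, {\em Harmonic curvature in dimension four}, J. Korean Math. Soc. 62 (2025), 217--252.

\bibitem{DS} A. Derdzi\'nski and C.-L. Shen, {\em Codazzi tensor fields, curvature and Pontryagin forms}, Proc. London Math. Soc. (3) 47 (1983), 15--26.

\bibitem{DG} D. DeTurck and H. Goldschmidt, {\em Regularity theorems in Riemannian geometry. II. Harmonic curvature and the Weyl tensor}, Forum Math. 1 (1989), 377--394.

\bibitem{DK} D. DeTurck and J. Kazdan, {\em Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. (4) 14 (1981), 249--260.

\bibitem{Ei} D. Eisenbud, {\em Commutative algebra with a view toward algebraic geometry}, Grad. Texts in Math. 150, Springer-Verlag, 1995.

\bibitem{Gu} M.J. Gursky, {\em Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. 318 (2000), 417--431.

\bibitem{Hi} N. Hitchin, {\em Compact four-dimensional Einstein manifolds}, J. Differential Geom. 9 (1974), 435--441.

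\bibitem{Ki} J. Kim, {\em On a classification of 4-d gradient Ricci solitons with harmonic Weyl curvature}, arXiv:1604.02827.

\bibitem{Ki2} J. Kim, {\em Classification of gradient Ricci solitons with harmonic Weyl curvature}, arXiv:2307.12243.

\bibitem{Li} F. Li, {\em Rigidity of complete gradient steady Ricci solitons with harmonic Weyl curvature}, arXiv:2101.12681.

\bibitem{Ma} B. Malgrange, {\em Syst\`emes diff\'erentiels involutifs}, Panoramas et Synth\`eses 19, Soc. Math. France, 2005.

\bibitem{OA} OpenAI, {\em Positively curved Einstein four-manifolds}, preprint, September 2026, github.com/openai/math.

\bibitem{Ri} E. Ribeiro Jr., {\em Rigidity of four-dimensional compact manifolds with harmonic Weyl tensor}, arXiv:1410.3398.

\bibitem{Ta} C.H. Taubes, {\em The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992), 163--253.

\end{thebibliography}
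\end{document}
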